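\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}

\newcommand{\pv}[1]{\mathbf{#1}}
\newcommand{\barH}{\overline{\pv H}}
\newcommand{\barGpi}{\overline{\pv G}_{\pi}}
\newcommand{\wh}{\widehat}
\newcommand{\til}{\widetilde}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rmk}[Thm]{Remark}
\numberwithin{equation}{section}

\title{From Aperiodic Pointlikes to Systems of Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the pseudovariety of aperiodic monoids is completely
tame: a finite system of equations with regular constraints that is
solvable in a free pro-aperiodic monoid is solvable by
$\omega$-terms, and solvability is decidable. We also prove that, for
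every decidable pseudovariety of groups $\pv H$, the pseudovariety
$\barH$ of monoids with subgroups in $\pv H$ is hyperdecidable. Both
results extend the decidability of pointlikes. They admit no common
generalization, since word equations are undecidable over $\barGpi$
for some recursive set of primes $\pi$.
\end{abstract}
\maketitle

\section{Introduction}
Henckell~\cite{Henckell} computed the pointlike sets for the
pseudovariety $\pv A$ of aperiodic semigroups. Henckell, Rhodes and
Steinberg~\cite{HRS} did the same for $\barGpi$, where $\pi$ is a
recursive set of primes, and van Gool and Steinberg~\cite{GS} for
$\barH$, where $\pv H$ is any decidable pseudovariety of groups.
Pointlikes correspond to the simplest system of equations,
$x_1=\cdots=x_n$. For groups, Ash~\cite{Ash} handled the system
associated to an arbitrary finite graph, and his theorem led to the
notions of hyperdecidability~\cite{Ahyper} and tameness~\cite{AS}.
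Their versions for all finite systems are called
\emph{complete}~\cite{Aunified}; for instance, the pseudovariety of
$\mathscr R$-trivial semigroups is completely tame~\cite{ACZR}.
Less has been established for $\pv A$. Idempotent pointlikes and
stable pairs and triples are decidable~\cite{HRSstable}, and Almeida,
Costa and Zeitoun~\cite{ACZpoint} showed that pointlikes and
idempotent pointlikes are witnessed by $\omega$-terms. Rhodes
announced that $\pv A$ is tame for graph systems (see~\cite{AS}), but
we know of no published proof; the recent survey~\cite{Asurvey} lists
$\pv A$ as tame for pointlikes.

We prove that $\pv A$ is completely tame, so that no restriction on
the shape of the system is needed. For graph systems we prove
decidability over $\barH$ for every decidable $\pv H$, which contains
the decidability theorems of~\cite{Henckell,HRS,GS}. The statement one
would like best is that all systems are decidable over all these
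pseudovarieties. We show that it is false, already for the family
$\barGpi$ of~\cite{HRS}. Our induction, on the size of a semigroup of
subsets and then on the alphabet, is the one that Place and
Zeitoun~\cite{PZ} and van Gool and Steinberg~\cite{GSmerge} used for
aperiodic pointlikes; it descends from the Krohn--Rhodes theorem and
from Wilke~\cite{Wilke}. What we add is a way to carry a whole system
of equations through the inductive step, and to solve the systems at
which the induction stops.

We begin with definitions and the statements of the results. Next we
encode constraints by weights and single out the irreducible ones, for
which long words take their values in a group. In the following
section we split a system with any other weight into two simpler
systems. Irreducible weights are then dealt with twice, first for
arbitrary systems over $\pv A$ and then for graph systems over
$\barH$. The undecidable example is constructed in the last section.

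\section{Systems of equations}
We refer to~\cite{Abook,qtheory} for finite and profinite monoids.
Fix a pseudovariety of groups $\pv H$, and let $\barH$ be the
pseudovariety of finite monoids whose subgroups are in $\pv H$. Thus
$\barH=\pv A$ when $\pv H$ is trivial, and we write $\barGpi$ when
$\pv H$ consists of the $\pi$-groups. The free pro-$\barH$ monoid on a
finite alphabet $A$ is denoted $F(A)$. It is metrizable and $A^*$ is a
dense set of isolated points. The remaining elements are called
\emph{infinite}; they form an ideal. For $B\subseteq A$ we identify
$F(B)$ with the closure of $B^*$, which is a clopen submonoid of $F(A)$
whose complement is an ideal. Working with monoids loses nothing: the
semigroup versions of our results are obtained by taking constraints
inside $A^+$.

An \emph{$\omega$-term} is built from symbols and $1$ by products and
$\omega$-powers. We write $\Omega(A)$ for the set of elements of $F(A)$
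represented by $\omega$-terms over $A$.

\begin{Def}[System]
A \emph{system} $\Sigma$ over $A$ consists of a finite set $X$ of
variables and finitely many equations between $\omega$-terms over
$X\cup A$. It is a \emph{word system} if no $\omega$-power occurs.
When $\pv H$ is nontrivial we consider only word systems. A
\emph{solution} is a map $\delta\colon X\to F(A)$ that satisfies the
equations, each letter of $A$ standing for itself. \emph{Constraints}
are regular languages $L_x\subseteq A^*$, for $x\in X$. A solution of
the constrained system must have $\delta(x)$ in the closure of $L_x$.
\end{Def}

The \emph{graph system} of a finite directed graph has the vertices and
edges as variables, and an equation $xy=z$ for each edge $y$ from $x$
to $z$. One calls $\barH$ \emph{hyperdecidable} if the solvability of
constrained graph systems is decidable; this is the problem of
recognizing inevitable labellings of graphs~\cite{Ahyper}. If
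$\varphi\colon A^*\to T$ is a homomorphism onto a finite monoid, then
$Z\subseteq T$ is $\barH$-pointlike precisely when the closures of the
languages $\varphi^{-1}(\tau)$, $\tau\in Z$, have a common
point~\cite{Aalg}. This is the solvability of a graph system with two
vertices and $|Z|$ parallel edges, the initial vertex being
constrained by $\{1\}$.

One half of each of our algorithms is the following standard fact.

\begin{Prop}\label{unsolvable}
If $\pv H$ is decidable, then the unsolvable constrained systems are
recursively enumerable.
\end{Prop}
\begin{proof}
Let $\psi\colon F(A)\to N$ be a continuous homomorphism with
$N\in\barH$. The assignments that meet the constraints and satisfy the
equations after applying $\psi$ form a closed subset of $F(A)^X$. It
is nonempty if and only if the equations can be solved in $N$ with each
$x$ in $\psi(L_x)$, which is decidable. These closed sets form a
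directed family whose intersection is the set of solutions. By
compactness, there is no solution if and only if one of them is empty.
\end{proof}

Here are our main results.

\begin{Thm}\label{mainA}
Let $\pv H$ be trivial. Suppose that a system with constraints $L_x$
has a solution, and let $\varphi\colon A^*\to T$ be a homomorphism to a
finite monoid recognizing every $L_x$. Then there are $\omega$-terms
$t_x$ over $A$ which form a solution and whose values in $T$ satisfy
$\varphi(t_x)\in\varphi(L_x)$.
\end{Thm}

\begin{Thm}\label{mainH}
The pseudovariety $\barH$ is hyperdecidable if and only if $\pv H$ is
decidable.
\end{Thm}

\begin{Thm}\label{mainU}
There is a recursive set of primes $\pi$ such that the solvability over
$\barGpi$ of word systems on a two-letter alphabet is undecidable, even
without constraints.
\end{Thm}

Since $x^{\omega-1}=x^\omega$ in $\pv A$, Theorem~\ref{mainA} says that
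$\pv A$ is completely reducible for the canonical signature $\kappa$.
Equality of $\omega$-terms over $\pv A$ is decidable by a theorem of
McCammond~\cite{McCammond}. These two properties are what complete
$\kappa$-tameness of $\pv A$ means.

\begin{Cor}
The pseudovariety $\pv A$ is completely $\kappa$-tame. The solvability
of constrained systems in free pro-aperiodic monoids is decidable.
\end{Cor}
\begin{proof}
Enumerate tuples of $\omega$-terms, testing the equations
by~\cite{McCammond} and the conditions $\varphi(t_x)\in\varphi(L_x)$ in
$T$. A tuple that passes is a solution, since replacing $\omega$ by
$n!$ exhibits $t_x$ as a limit of words of $L_x$. By
Theorem~\ref{mainA}, such a tuple exists for each solvable system. Now
use Proposition~\ref{unsolvable}.
\end{proof}

\begin{Cor}
Let $\pv H$ be trivial. A finite set of equations and inequations
between $\omega$-terms that can be satisfied in $F(A)$ can be satisfied
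in $\Omega(A)$.
\end{Cor}
\begin{proof}
The inequations hold on a product of clopen neighbourhoods of a given
solution, and every clopen set is the closure of a regular language.
\end{proof}

\section{Weights}
Fix a finite monoid $T$, and let $P(T)$ be the monoid of its nonempty
subsets.

\begin{Def}[Weight]
A \emph{weight} on $A$ is a homomorphism $\rho\colon A^*\to P(T)$. For
$u\in F(A)$, let $\wh\rho(u)$ be the set of $\tau\in T$ such that $u$
is a limit of words $w_n$ with $\tau\in\rho(w_n)$.
\end{Def}

\begin{Lemma}\label{weights}
Let $\rho$ be a weight on $A$.
\begin{enumerate}
\item $\wh\rho$ extends $\rho$, and
$\wh\rho(u)\wh\rho(v)\subseteq\wh\rho(uv)$.
\item Each $u\in F(A)$ has a clopen neighbourhood $U$ such that
$\wh\rho(u)$ is the union of the sets $\rho(w)$ with $w\in U\cap A^*$.
\item Let $\sigma$ be a weight on $D$ and $\theta\colon F(D)\to F(A)$ a
continuous homomorphism. If $\sigma(d)\subseteq\wh\rho(\theta(d))$ for
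all $d\in D$, then $\wh\sigma(u)\subseteq\wh\rho(\theta(u))$ for all
$u\in F(D)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
The set $\Gamma_\rho=\{(\tau,u)\mid \tau\in\wh\rho(u)\}$ is the closure
of the submonoid of $T\times F(A)$ generated by the pairs $(\tau,a)$
with $a\in A$ and $\tau\in\rho(a)$. As words are isolated, (1) follows.
For (2), choose $U$ disjoint from the finitely many closed sets
$\{v\mid\tau\in\wh\rho(v)\}$ with $\tau\notin\wh\rho(u)$. For (3), the
inverse image of $\Gamma_\rho$ under $\mathrm{id}\times\theta$ is a
closed submonoid containing the generators of $\Gamma_\sigma$.
\end{proof}

Let $S=S(\rho)$ be the set of nonempty unions of sets $\rho(w)$ with
$w\in A^+$. Define $S_1$ in the same way with $w\in A^*$. Both are
closed under products and unions, $S$ is an ideal of the monoid $S_1$,
and $\wh\rho$ takes its values in $S_1$ by Lemma~\ref{weights}(2).

\begin{Def}[Irreducible]
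The \emph{size} of $\rho$ is the pair $(|S(\rho)|,|A|)$; sizes are
ordered lexicographically. We call $\rho$ \emph{irreducible} if
$S_1\rho(a)=S=\rho(a)S_1$ for all $a\in A$.
\end{Def}

\begin{Lemma}\label{group}
If $\rho$ is irreducible, there are a subgroup $G$ of $S_1$ and an onto
homomorphism $\psi\colon A^*\to G$ such that $\psi(w)=\rho(w)$ for all
sufficiently long words $w$.
\end{Lemma}
\begin{proof}
If $A$ is empty, take $G$ trivial. Otherwise let $I_n$ be the set of
nonempty unions of sets $\rho(w)$ with $|w|\geq n$. We claim that
$I_n=\rho(w)S_1$ whenever $|w|=n$. This holds for $n=0$. Assume it for
$n$, and let $|w|=n$ and $a\in A$. The set $\rho(wa)S_1=\rho(w)S$ is
contained in $I_{n+1}$ and is closed under unions. If $|v|=n$ and
$v'\in A^+$, then $\rho(vv')\in\rho(w)S_1\rho(v')\subseteq\rho(w)S$.
This proves the claim. Dually, $I_n=S_1\rho(w)$.

The descending chain $I_n$ is constant from some $N$ on. Hence the
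semigroup $G=\{\rho(w)\mid |w|\geq N\}$ lies in one $\mathscr H$-class
of $S_1$ and is a group. Let $E$ be its identity. For any word $w$,
both $E\rho(w)$ and $\rho(w)E$ belong to $G$, so both equal
$E\rho(w)E$. We may therefore take $\psi(w)=E\rho(w)$.
\end{proof}

For irreducible $\rho$, let $K$ be the least normal subgroup of $G$
with $G/K\in\pv H$. Then $\psi$ induces a continuous onto homomorphism
$\chi\colon F(A)\to G/K$. A coset $C\in G/K$ is a collection of subsets
of $T$, and we write $\bigcup C$ for their union. The lifting argument
in the next proof is the one showing in~\cite{GS} that $K$ is pointlike.

\begin{Lemma}\label{full}
Let $\rho$ be irreducible and $A\neq\emptyset$. Then
$\wh\rho(u)\subseteq\bigcup\chi(u)$ for every infinite $u$. There is an
element $f\in F(A)$ such that equality holds for every infinite $u$
having $f$ as a factor, and in particular on the minimal ideal. If
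$\pv H$ is trivial, we can take $f\in\Omega(A)\setminus A^*$.
\end{Lemma}
\begin{proof}
Let $\Delta$ be the closure of $\{(\psi(w),w)\mid w\in A^*\}$ in
$G\times F(A)$. It is a closed submonoid. The fibre
$\Delta(u)=\{g\mid(g,u)\in\Delta\}$ is a nonempty subset of $\chi(u)$.
If $u$ is infinite, then the words near $u$ are long, so
$\wh\rho(u)=\bigcup\Delta(u)$. This gives the inclusion. If
$K\subseteq\Delta(f)$, then $\Delta(ufv)\supseteq\Delta(u)K\Delta(v)$
contains a coset of $K$ and so equals $\chi(ufv)$. It remains to find
such an $f$.

Let $(1,f)$ be an idempotent of the minimal ideal of $\Delta$. The
maximal subgroup $\Delta_0=(1,f)\Delta(1,f)$ projects onto $G$. Let $N$
be the kernel of its projection to $F(A)$, and $N'$ the image of $N$ in
$G$. Since $\Delta_0/N$ is pro-$\pv H$, we have $G/N'\in\pv H$. Thus
$K\subseteq N'\subseteq\Delta(f)$.

If $\pv H$ is trivial, choose $w_g\in A^+$ with $\psi(w_g)=g$ for each
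$g\in G$. Then $g\in\Delta(w_g^{\omega+1})=\Delta(w_g^\omega)$ and
$1\in\Delta(w_g^\omega)$. So $f=\prod_{g\in G}w_g^\omega$ has
$\Delta(f)=G$.
\end{proof}

\begin{Def}[Labelled system]
A \emph{labelled system} $(\Sigma,\rho,\lambda)$ consists of a system
over $A$, a weight on $A$ and a map $\lambda\colon X\to P(T)$. A
\emph{solution} is a solution $\delta$ of $\Sigma$ with
$\lambda(x)\subseteq\wh\rho(\delta(x))$ for all $x\in X$.
\end{Def}

\begin{Rmk}\label{translate}
Let $\varphi\colon A^*\to T$ recognize the constraints $L_x$ of a system
$\Sigma$, and put $\rho(w)=\{\varphi(w)\}$. Then $\delta$ solves the
constrained system if and only if it solves $(\Sigma,\rho,\lambda)$ for
one of the finitely many labellings $\lambda(x)=\{\tau_x\}$ with
$\tau_x\in\varphi(L_x)$.
\end{Rmk}

\section{Splitting a system at a letter}
Fix $c\in A$ and put $B=A\setminus\{c\}$. A word containing $c$ has the
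form $u\,c\,(b_1c)\cdots(b_kc)\,v$ with $u,b_i,v\in B^*$. We shall treat
the blocks $b_ic$ as letters of a new alphabet $D$. When two such words
are multiplied, one new block appears where they meet. A system creates
only finitely many such blocks, which is why a finite $D$ will suffice.

\begin{Def}[Splitting]\label{splitting}
Let $\Sigma$ be a system over $A$. Choose $Y\subseteq X$ and a finite
alphabet $D$. A term is \emph{long} if it contains $c$ or a variable
from $Y$, and \emph{short} otherwise. We require that the two sides of
each equation be both long or both short. Take new variables
$x',\til x,x''$ for $x\in Y$. To each long subterm $t$ occurring in
$\Sigma$ we assign a triple $(t',\til t,t'')$ by the following rules:
\begin{align*}
c&\mapsto(1,1,1),\qquad x\mapsto(x',\til x,x'')&&(x\in Y),\\
st&\mapsto(st',\til t,t'')&&(s\text{ short}),\\
st&\mapsto(s',\til s,s''t)&&(t\text{ short}),\\
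st&\mapsto(s',\til s\,d\,\til t,t'')&&(s,t\text{ long}),\\
t^\omega&\mapsto(t',\til t\,(d\,\til t\,)^\omega,t'').
\end{align*}
At each use of the last two rules we choose a letter $d\in D$ and record
the \emph{junction equation} $s''t'=d$, respectively $t''t'=d$.

The \emph{inner system} $\Sigma_1$ is over $B$. Its variables are the
elements of $X\setminus Y$, the $x'$ and $x''$, and the elements of $D$.
It consists of the short equations of $\Sigma$, the junction equations,
and $s'=t'$ and $s''=t''$ for each long equation $s=t$. The \emph{outer
system} $\Sigma_2$ is over $D$. It has variables $\til x$ and an
equation $\til s=\til t$ for each long equation $s=t$. We call
$(\Sigma_1,\Sigma_2)$ a \emph{splitting} of $\Sigma$.
\end{Def}

So the elements of $D$ are variables of $\Sigma_1$ and constants of
$\Sigma_2$. A word system splits into word systems.

\begin{Def}[Inference]\label{inference}
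We say that $(\Sigma,\rho,\lambda)$ \emph{follows from}
$(\Sigma_1,\rho|_{B^*},\lambda_1)$ and $(\Sigma_2,\sigma,\lambda_2)$ if
$(\Sigma_1,\Sigma_2)$ is a splitting of $\Sigma$, if
$\lambda(x)\subseteq\lambda_1(x)$ for $x\notin Y$, and if one of the
next two lines holds for all $d\in D$ and $x\in Y$:
\begin{align}
\sigma(d)&=\lambda_1(d)\rho(c),&
\lambda(x)&\subseteq\lambda_1(x')\rho(c)\lambda_2(\til x)\lambda_1(x'');
\label{right}\\
\sigma(d)&=\rho(c)\lambda_1(d),&
\lambda(x)&\subseteq\lambda_1(x')\lambda_2(\til x)\rho(c)\lambda_1(x'').
\label{left}
\end{align}
\end{Def}

\begin{Prop}\label{merge}
A labelled system that follows from two solvable ones is solvable. If
the two have solutions in $\Omega(B)$ and $\Omega(D)$, then it has a
solution in $\Omega(A)$.
\end{Prop}
\begin{proof}
Let $\delta_1$ and $\delta_2$ solve the inner and outer systems. Define
a continuous homomorphism $\theta\colon F(D)\to F(A)$ by
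$\theta(d)=\delta_1(d)c$. Put $\delta(x)=\delta_1(x)$ for $x\notin Y$,
and define $\delta$ on $Y$ by the formula
\begin{equation}\label{formula}
\delta(t)=\delta_1(t')\,c\,\theta(\delta_2(\til t\,))\,\delta_1(t'').
\end{equation}
By induction, \eqref{formula} holds for all long subterms $t$. It is
clear for $c$ and for products with a short factor. For a product of
long terms, the junction equation gives
$\delta_1(s'')\delta_1(t')c=\theta(d)$. For an $\omega$-power it gives
\[
\delta(t)^{n+1}=\delta_1(t')\,c\,
\theta\bigl(\delta_2(\til t\,(d\,\til t\,)^n)\bigr)\,\delta_1(t''),
\]
and we pass to the limit using $u^{\omega+1}=u^\omega$. (Recall that
$\omega$-powers occur only when $\pv H$ is trivial.) Hence $\delta$
solves $\Sigma$.

In case \eqref{right} we have $\sigma(d)\subseteq\wh\rho(\theta(d))$, so
$\lambda(x)\subseteq\wh\rho(\delta(x))$ by parts (1) and (3) of
Lemma~\ref{weights}. In case \eqref{left} use instead the homomorphism
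$\theta'(d)=c\delta_1(d)$, which satisfies $c\theta(u)=\theta'(u)c$.
The last assertion is clear from \eqref{formula}.
\end{proof}

For the converse we need to decompose elements of $F(A)$. Given a finite
discrete set $D$ and a continuous map $r\colon F(B)\to D$, let $M$ be
the disjoint union of $F(B)$ and $F(B)\times F(D)\times F(B)$. Extend
the product of $F(B)$ by
\begin{gather*}
b(u,z,v)=(bu,z,v),\qquad (u,z,v)b=(u,z,vb),\\
(u_1,z_1,v_1)(u_2,z_2,v_2)=(u_1,\,z_1\,r(v_1u_2)\,z_2,\,v_2).
\end{gather*}

\begin{Lemma}\label{triples}
There is a continuous homomorphism $\eta\colon F(A)\to M$ which is the
identity on $F(B)$ and sends $c$ to $(1,1,1)$. If $u\notin F(B)$, then
$\eta(u)$ is a triple whose first and last coordinates do not depend on
$D$ or $r$.
\end{Lemma}
\begin{proof}
The product is associative and continuous, and $M$ is compact and
totally disconnected. So $M$ is a profinite monoid. A closed subgroup
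either lies in $F(B)$ or consists of triples $(u,z,v)$ with $u,v$ fixed.
In the second case $(u,z,v)\mapsto z\,r(vu)$ is a continuous
homomorphism to $F(D)$. It is injective, because the product of
$(u,z,v)$ with the identity of the subgroup depends only on $z\,r(vu)$.
Thus all closed subgroups are pro-$\pv H$. Since subgroups of finite
continuous quotients lift to closed subgroups, $M$ is pro-$\barH$, and
$\eta$ exists. For words $u,b_i,v\in B^*$ we have
\begin{equation}\label{eta}
\eta(u\,c\,b_1c\cdots b_kc\,v)=(u,\,r(b_1)\cdots r(b_k),\,v).
\end{equation}
The last assertion follows by continuity.
\end{proof}

\begin{Prop}\label{split}
Suppose that $(\Sigma,\rho,\lambda)$ is solvable and that $\rho$ is not
irreducible. Then it follows from two solvable labelled systems whose
weights have smaller size than $\rho$.
\end{Prop}
\begin{proof}
Suppose first that $S_1\rho(c)\neq S$ for some $c\in A$. Let $\delta$ be
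a solution and put $Y=\{x\mid\delta(x)\notin F(B)\}$. A term is long
exactly when its value is outside $F(B)$, so the requirement of
Definition~\ref{splitting} is met. Put $\delta_1(x)=\delta(x)$ for
$x\notin Y$. For $x\in Y$, let $\delta_1(x')$ and $\delta_1(x'')$ be
the first and last coordinates of $\eta(\delta(x))$, which do not depend
on $r$. The left side of each junction equation now has a value in
$F(B)$. Let $J$ be the finite set of these values.

For each $u\in F(B)$ choose a clopen neighbourhood $U_u\subseteq F(B)$
as in Lemma~\ref{weights}(2). By compactness there is a finite set $D$
with $J\subseteq D\subseteq F(B)$ such that the $U_d$, $d\in D$, cover
$F(B)$. Choose a partition of $F(B)$ into clopen sets $V_d$, $d\in D$,
with $d\in V_d\subseteq U_d$, and let $r$ take the value $d$ on $V_d$.
Then
\begin{equation}\label{retraction}
r(d)=d\quad(d\in D),\qquad
\rho(b)\subseteq\wh\rho(r(b))\quad(b\in B^*).
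\end{equation}
Regard $D$ as an alphabet. At each junction choose the letter which is
the value of the left side, and put $\delta_1(d)=d$. The junction
equations then hold. Let $\delta_2(\til x)$ be the middle coordinate of
$\eta(\delta(x))$. The rules of Definition~\ref{splitting} copy the
operations of $M$, and $r$ fixes $J$. So induction gives
\[
\eta(\delta(t))=(\delta_1(t'),\delta_2(\til t\,),\delta_1(t''))
\]
for every long subterm $t$. Therefore $\delta_1$ solves $\Sigma_1$ and
$\delta_2$ solves $\Sigma_2$.

Put $\lambda_1=\wh\rho\circ\delta_1$, $\sigma(d)=\lambda_1(d)\rho(c)$
and $\lambda_2=\wh\sigma\circ\delta_2$. Both labelled systems are
solvable, and $\lambda(x)\subseteq\lambda_1(x)$ for $x\notin Y$. To check
\eqref{right}, let $x\in Y$ and $\tau\in\lambda(x)$. Choose words
$w_n\to\delta(x)$ with $\tau\in\rho(w_n)$; we may assume that they all
contain $c$. Write $\eta(w_n)=(u_n,z_n,v_n)$. By \eqref{eta} and
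\eqref{retraction},
\[
\tau\in\rho(u_n)\rho(c)\sigma(z_n)\rho(v_n).
\]
As $\eta(w_n)\to\eta(\delta(x))$, Lemma~\ref{weights}(2) shows that for
large $n$ this set is contained in
$\lambda_1(x')\rho(c)\lambda_2(\til x)\lambda_1(x'')$.

It remains to compare sizes. We have $S(\rho|_{B^*})\subseteq S$ and
$|B|<|A|$. The set $S_1\rho(c)$ contains each $\sigma(d)$ and is closed
under products and unions. Hence
$S(\sigma)\subseteq S_1\rho(c)\subsetneq S$.

If instead $\rho(c)S_1\neq S$ for some $c$, use the same splitting with
$\sigma(d)=\rho(c)\lambda_1(d)$. Grouping the word in \eqref{eta} as
$u(cb_1)\cdots(cb_k)cv$ gives \eqref{left}, and
$S(\sigma)\subseteq\rho(c)S_1\subsetneq S$.
\end{proof}

\section{Rays and the aperiodic case}
In this section $\pv H$ is trivial. We write $F=F(A)$ and
$\Omega=\Omega(A)$, and use three known facts.
\begin{itemize}
\item[(A1)] $F$ is equidivisible: if $uv=u'v'$, then there is $t\in F$
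with $u=u't$ and $tv=v'$, or with $u'=ut$ and
$v=tv'$~\cite{AC,HRSstable}.
\item[(A2)] Every factor in $F$ of an element of $\Omega$ belongs to
$\Omega$~\cite{ACZfactor}.
\item[(A3)] If $\varphi\colon A^*\to T$ is a homomorphism and
$u\in\Omega$ is in the closure of $\varphi^{-1}(\tau)$, then $u$ is
represented by an $\omega$-term whose value in $T$ is $\tau$.
\end{itemize}
The last is the $\kappa$-fullness of $\pv A$~\cite{ACZclosure}. (A power
$s^{\omega-1}$ may be replaced by a suitable $s^\omega s^j$ without
changing its value in $F$ or in $T$.)

Call the elements of $F\setminus\Omega$ \emph{wild}. They form an ideal
by (A2). Our plan is to replace each wild value of a solution by an
element $pes$ of $\Omega$, where $e$ absorbs everything that the
equations place between two copies of it.

\begin{Lemma}\label{absorb}
Let $f,w_1,\ldots,w_n\in\Omega$. There is $e\in\Omega$ having $f$ as a
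factor and satisfying $ew_ie=e$ for all $i$.
\end{Lemma}
\begin{proof}
Put $e_0=f^\omega$ and $e_i=(e_{i-1}w_ie_{i-1})^\omega$. Then
$e_ie_j=e_i=e_je_i$ for $j\leq i$. By aperiodicity,
$e_iw_ie_i=e_i(e_{i-1}w_ie_{i-1})e_i=e_i$. Hence
$e_nw_ie_n=e_n(e_iw_ie_i)e_n=e_n$, and we take $e=e_n$.
\end{proof}

To find the elements $p$, declare two wild elements equivalent if they
have a common wild prefix. This relation is transitive because, by
(A1), any two prefixes of an element are comparable.

\begin{Def}[Ray]
A \emph{ray} is an equivalence class $[\xi]$ of wild elements. The
monoid $\Omega$ acts on rays by $u[\xi]=[u\xi]$.
\end{Def}

\begin{Lemma}\label{rays}
Let $R,R'$ be rays and $u,v\in\Omega$.
\begin{enumerate}
\item If $uR=vR'$, then there is $t\in\Omega$ with $u=vt$ and $tR=R'$,
or with $v=ut$ and $R=tR'$.
\item If $uR=R$, then $u^\omega R=R$.
\end{enumerate}
\end{Lemma}
\begin{proof}
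Write $R=[\xi]$ and $R'=[\xi']$. For (1), let $\zeta$ be a common wild
prefix of $u\xi$ and $v\xi'$. It is not a prefix of $u$, by (A2). So
(A1) gives $\zeta=u\xi_1$ with $\xi_1$ a prefix of $\xi$. Then $\xi_1$
is wild and $[\xi_1]=R$. Likewise $\zeta=v\xi_1'$ with $[\xi_1']=R'$.
Apply (A1) to $u\xi_1=v\xi_1'$. The resulting $t$ is a factor of $u$ or
of $v$, so it lies in $\Omega$.

For (2), the elements $u^n\xi$ and $\xi$ have a common wild prefix,
which begins with $u^n$ by the same argument. So each $u^n$ is a prefix
of $\xi$. The prefixes of $\xi$ form a closed set, so $u^\omega$ is one
of them and $u^\omega\xi=\xi$.
\end{proof}

The next proof is a form of Stenstr\"om's argument for strongly flat
actions~\cite{Stenstrom}.

\begin{Lemma}\label{lift}
Let $(R_i)_{i\in I}$ be a finite family of rays satisfying finitely many
relations of the form $R_i=uR_j$ with $u\in\Omega$. Then there are
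$p_i\in\Omega$ with $p_i=up_j$ for each of these relations.
\end{Lemma}
\begin{proof}
We process the relations one at a time. We maintain a partition of $I$,
a ray $Q_C$ for each block $C$, and elements $p_i\in\Omega$ with
$R_i=p_iQ_C$ for $i\in C$. Each relation already processed will have its
two indices in one block and will hold for the $p_i$. Start with
singleton blocks and $p_i=1$. Multiplying all $p_k$ of one block on the
right by the same element preserves the relations already processed.

Let $R_i=uR_j$ be the next relation, with $i\in C$ and $j\in C'$. Then
$p_iQ_C=up_jQ_{C'}$, and Lemma~\ref{rays}(1) provides an element $t$.
Suppose $C\neq C'$. If $p_i=up_jt$ and $tQ_C=Q_{C'}$, replace $p_k$ by
$p_kt$ for $k\in C'$ and merge the blocks, keeping the ray $Q_C$. If
$up_j=p_it$ and $Q_C=tQ_{C'}$, do the same with $C$ and $C'$ exchanged.

Suppose $C=C'$. In both alternatives $tQ_C=Q_C$ and, by aperiodicity,
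$p_it^\omega=up_jt^\omega$. Since $t^\omega Q_C=Q_C$ by
Lemma~\ref{rays}(2), we may replace $p_k$ by $p_kt^\omega$ for $k\in C$.
\end{proof}

\begin{Prop}\label{baseA}
A solvable labelled system with irreducible weight has a solution in
$\Omega$.
\end{Prop}
\begin{proof}
Let $\delta$ be a solution, and call a variable wild if its value is
wild. We may assume that some variable is wild, so $A\neq\emptyset$.
After adding variables for subterms, we may also assume that every
equation has one of the forms $x=a$ (with $a\in A\cup\{1\}$), $xy=z$ or
$x^\omega=z$. In the last two forms, $z$ is wild if and only if some
variable on the left is wild.

We seek $p_x,s_x\in\Omega$, for the wild variables $x$, satisfying the
following conditions.
\[
\begin{array}{lll}
xy=z,\ x\text{ and }y\text{ wild:}& p_z=p_x,& s_z=s_y;\\
xy=z,\ \text{only }x\text{ wild:}& p_z=p_x,& s_z=s_x\delta(y);\\
xy=z,\ \text{only }y\text{ wild:}& p_z=\delta(x)p_y,& s_z=s_y;\\
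x^\omega=z,\ x\text{ wild:}& p_z=p_x,& s_z=s_x.
\end{array}
\]
The rays $[\delta(x)]$ satisfy the conditions imposed on the $p_x$. So
Lemma~\ref{lift} provides the $p_x$, and its left-right dual provides
the $s_x$. Let $f\in\Omega$ be as in Lemma~\ref{full}. By
Lemma~\ref{absorb} there is $e\in\Omega$ having $f$ as a factor, with
$es_xp_ye=e$ for all wild $x,y$.

Put $\delta'(x)=p_xes_x$ if $x$ is wild and $\delta'(x)=\delta(x)$
otherwise. For wild $x,y$ we have $\delta'(x)\delta'(y)=p_xes_y$; in
particular, $\delta'(x)$ is idempotent. The displayed conditions now
show that $\delta'$ satisfies all equations. Finally, $G/K$ is trivial,
so for wild $x$ Lemma~\ref{full} gives
$\wh\rho(\delta(x))\subseteq\bigcup G=\wh\rho(\delta'(x))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainA}]
Every solvable labelled system, over any alphabet $A$, has a solution in
$\Omega(A)$. This follows by induction on the size of the weight, using
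Proposition~\ref{baseA} for irreducible weights and
Propositions~\ref{split} and~\ref{merge} for the others. By
Remark~\ref{translate}, a solvable constrained system therefore has a
solution in $\Omega(A)$. Apply (A3) to each of its values.
\end{proof}

\section{Certificates for graph systems}
We return to an arbitrary $\pv H$. First we enlarge the class of graph
systems so that it is closed under splitting.

\begin{Def}[Graph-like]
A system is \emph{graph-like} if its variables are partitioned into
\emph{vertices} and \emph{edges}, every equation has the form $xwy=z$
where $x$ is a vertex or $1$, $w\in A^*$, $y$ is an edge or $1$ and $z$
is a vertex, and no edge occurs in two equations.
\end{Def}

\begin{Lemma}\label{graphlike}
Both members of a splitting of a graph-like system are graph-like.
\end{Lemma}
\begin{proof}
Let $x',\til x,x''$ be of the same kind as $x$, and let the elements of
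$D$ be vertices of $\Sigma_1$. Consider a long equation $t=z$ with
$t=xwy$. The terms $t'$ and $t''$ and the left sides of its junction
equations are obtained by replacing a long $x$ by $x'cx''$ and a long
$y$ by $y'cy''$, and cutting at every $c$. Each piece has the required
form, and each edge lies in only one piece. The pieces are equated to
the vertices $z'$, $z''$ and elements of $D$. Finally, $\til t$ is a
word over $D$, possibly preceded by $\til x$ and followed by $\til y$.
\end{proof}

Let $m$ be the least common multiple of the orders of the cyclic groups
in $\pv H$, with $m=0$ if these orders are unbounded. If a word $v$ is
an $m$th power, then $v^{\omega+1}=v^\omega$ in $F(A)$. The next facts
are standard, and the first also holds in its left-right dual form.

\begin{Lemma}\label{cancel}
Let $\xi,\zeta\in F(A)$.
\begin{enumerate}
\item If $\xi u=\zeta v$ with $u,v\in A^*$ and $|u|\geq|v|$, then $u=tv$
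and $\zeta=\xi t$ for some word $t$.
\item If $\zeta v^n=\zeta$ with $v$ a primitive word and $n\geq1$, then
$m\neq0$ and $m$ divides $n$.
\end{enumerate}
\end{Lemma}
\begin{proof}
For (1), it suffices to show that $\xi a=\zeta b$, with $a,b\in A$,
implies $a=b$ and $\xi=\zeta$. Let $\varphi\colon F(A)\to N$ be a
continuous homomorphism with $N\in\barH$. Make $\{1\}\cup(N\times A)$ a
monoid by $(g,a)(h,b)=(g\varphi(a)h,b)$. Its subgroups embed in $N$ via
$(g,a)\mapsto g\varphi(a)$, so it is in $\barH$. The homomorphism given
by $a\mapsto(1,a)$ sends $\xi a$ to $(\varphi(\xi),a)$. Since $\varphi$
is arbitrary, (1) follows.

For (2), let $\mathbb Z/k\mathbb Z\in\pv H$. Record for each word its
prefix and suffix of length $|v|-1$ (the word itself, if it is shorter)
and its number of occurrences of $v$ modulo $k$. This defines a finite
quotient of $A^*$ whose subgroups embed in $\mathbb Z/k\mathbb Z$. So
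the count modulo $k$ extends continuously to $F(A)$. As $v$ is
primitive, $wv^{n+1}$ has exactly $n$ more occurrences of $v$ than $wv$,
for every word $w$. Now $\zeta v^{n+1}=\zeta v$ gives $k\mid n$.
\end{proof}

\begin{Def}[Certificate]
Let $(\Sigma,\rho,\lambda)$ be graph-like with $\rho$ irreducible. An
edge occurring in no equation is counted as a vertex. A
\emph{certificate} consists of:
\begin{itemize}
\item a set $I\subseteq X$, which is empty if $A$ is empty;
\item a word $u_x$ with $\lambda(x)\subseteq\rho(u_x)$, for each
$x\notin I$;
\item a coset $\gamma_x\in G/K$ with
$\lambda(x)\subseteq\bigcup\gamma_x$, for each $x\in I$;
\item words $p_x,v_x,q_x$, with $v_x$ an $m$th power, for each vertex
$x\in I$.
\end{itemize}
Put $u_1=1$, and $\gamma_x=\chi(u_x)$ if $x\notin I$ or $x=1$. For each
equation $xwy=z$ we require that $\gamma_x\chi(w)\gamma_y=\gamma_z$,
that $z\in I$ if and only if $x\in I$ or $y\in I$, and that:
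\begin{enumerate}
\item[(a)] if $z\notin I$, then $u_xwu_y=u_z$;
\item[(b)] if $x\in I$, then $p_x=p_z$;
\item[(c)] if $x\in I$ and $y\notin I$, then $v_x=v_z$ and
$v_x^iq_xwu_y=v_x^jq_z$ for some $i,j\geq0$ (given as part of the
certificate);
\item[(d)] if $x\notin I$ and $y\in I$, then $u_xw$ is a prefix of
$p_z$.
\end{enumerate}
\end{Def}

\begin{Prop}\label{baseH}
A graph-like labelled system with irreducible weight is solvable if and
only if it has a certificate.
\end{Prop}
\begin{proof}
Suppose we have a certificate. Fix $e$ in the minimal ideal of $F(A)$
and, for each $C\in G/K$, a word $g_C$ with $\chi(g_C)=C$. Put
$\delta(x)=u_x$ for $x\notin I$. For a vertex $x\in I$ put
\[
\delta(x)=p_x\,e\,g_C\,v_x^\omega\,q_x,
\]
where $C$ is the unique coset making $\chi(\delta(x))=\gamma_x$.
Equations of type (a) hold. For an equation of type (c) we have
$p_x=p_z$ and $v_x^\omega q_xwu_y=v_z^\omega q_z$. As
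$\gamma_x\chi(w)\gamma_y=\gamma_z$, the same coset $C$ is used for $x$
and $z$, so the equation holds.

Now let $y\in I$ be an edge and $xwy=z$ its equation. Then $\delta(x)w$
is a prefix of $\delta(z)$. If $x\notin I$, this is (d). If $x\in I$,
both elements are right multiples of $p_ze$, which lies in the minimal
ideal, and so they are $\mathscr R$-equivalent. Write
$\delta(z)=\delta(x)wh$ and put $\delta(y)=h\delta(z)^\omega$. The
equation holds because $\delta(z)$ is a group element, and cancelling in
$G/K$ gives $\chi(\delta(y))=\gamma_y$. For all $x\in I$, the element
$\delta(x)$ is in the minimal ideal, so
$\wh\rho(\delta(x))=\bigcup\gamma_x$ by Lemma~\ref{full}. Thus $\delta$
is a solution.

Conversely, let $\delta$ be a solution. Let $I$ consist of the variables
with infinite value. Put $u_x=\delta(x)$ for $x\notin I$ and
$\gamma_x=\chi(\delta(x))$ for $x\in I$. The conditions on $\lambda$
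hold by Lemma~\ref{full}. An infinite element has a unique prefix of
each finite length. Take for $p_x$ the prefix of $\delta(x)$ of length
$\ell$, where $\ell$ exceeds the lengths of the words $u_xw$ in (d).
All requirements except (c) then hold.

Join the vertices $x,z\in I$ whenever there is an equation $xwy=z$ of
type (c), and consider one connected component. There are an infinite
$\zeta$ and words $q_x$ with $\delta(x)=\zeta q_x$ throughout the
component. To see this, start with one vertex and add the others one at
a time. Passing from $x$ to $z$ is immediate. To pass from $z$ to $x$,
first move a suffix of $\zeta$ of length $|wu_y|$ into all the words
already chosen, and then apply Lemma~\ref{cancel}(1).

For each equation of type (c) in the component, we have
$\zeta q_xwu_y=\zeta q_z$. By Lemma~\ref{cancel}(1), one of the words
$q_xwu_y$ and $q_z$ is obtained from the other by prefixing a word $t$
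with $\zeta t=\zeta$. Any two words $t,t'$ fixing $\zeta$ commute, by
Lemma~\ref{cancel}(1) applied to $\zeta tt'=\zeta t't$. If some such
word is nonempty, then all are powers of one primitive word $v$, and
hence of $v^m$ by Lemma~\ref{cancel}(2). In that case put $v_x=v^m$ on
the whole component. Otherwise put $v_x=1$. This gives (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainH}]
If $\barH$ is hyperdecidable, then its pointlikes are decidable, and so
is membership in $\barH$ and in $\pv H$.

Suppose that $\pv H$ is decidable. Call a graph-like labelled system
\emph{derivable} if it has irreducible weight and a certificate, or if
it follows from two derivable systems. Derivable systems are solvable by
Propositions~\ref{baseH} and~\ref{merge}. Solvable ones are derivable by
induction on the size of the weight, using Propositions~\ref{baseH}
and~\ref{split} and Lemma~\ref{graphlike}.

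The group $G$ and the map $\psi$ are computable from $\rho$, and so is
$K$ because $\pv H$ is decidable. The integer $m$ is a constant
depending only on $\pv H$. Hence certificates can be checked
effectively, as can the conditions of Definition~\ref{inference}. So the
solvable graph-like labelled systems are recursively enumerable,
uniformly in $T$. Remark~\ref{translate} and
Proposition~\ref{unsolvable} complete the proof.
\end{proof}

\section{Construction of an undecidable example}
We now prove Theorem~\ref{mainU}. Following an idea of Mal'cev, we use
commutators to multiply exponents. We first choose the set of primes.

\begin{Lemma}\label{primes}
There are a recursive set $\pi$ of odd primes and a computable sequence
of primes $r_1,r_2,\ldots$ outside $\pi$ such that it is undecidable,
given $n$, whether $r_n$ is a square modulo every $q\in\pi$.
\end{Lemma}
\begin{proof}
Let $n_1,n_2,\ldots$ be a computable enumeration of a nonrecursive set
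$E$ of positive integers. We choose primes in stages, each larger than
all those chosen before. At stage $i$, first choose the missing $r_n$
with $n\leq\max(i,n_i)$, subject to
$r_n\equiv1\pmod{4q_1\cdots q_{i-1}}$. Then choose a prime $q_i$ that is
a nonsquare modulo $r_{n_i}$ and is congruent to $1$ modulo every other
$r_n$ chosen so far. Dirichlet's theorem guarantees that these searches
end. The set $\pi=\{q_1,q_2,\ldots\}$ is enumerated in increasing order,
so it is recursive. By quadratic reciprocity, $r_n$ is a nonsquare
modulo $q_i$ exactly when $n=n_i$. So $r_n$ is a square modulo all
$q\in\pi$ exactly when $n\notin E$.
\end{proof}

Write $[g,h]=g^{-1}h^{-1}gh$. Nikolov and Segal~\cite{NS} proved that a
simple commutator word has bounded width in finite groups with a given
number of generators. In particular, there is a constant $k$ such that,
in every two-generator finite group, each element of the third term of
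the lower central series is a product of $k$ elements of the form
$[[g_1,g_2],g_3]$. (The inverse of such an element has the same form.)
By compactness, this also holds for the closed third term $\gamma_3(P)$
in a two-generator profinite group $P$.

For $r\geq1$ we define a word system $\Sigma_r$ over $\{a,b\}$. It has a
variable $e$, variables $\alpha,\beta,x,y$, and $6k$ auxiliary
variables. Each variable $g\neq e$ just listed has a partner $\bar g$.
The first equations are
\[
e^2=e,\quad \alpha=eae,\quad \beta=ebe,\quad
g=ege,\quad \bar g=e\bar ge,\quad g\bar g=e,\quad \bar gg=e.
\]
They place all values in the maximal subgroup at $e$, so commutators can
be written as words. Let $W_1$ and $W_2$ be products of $k$ commutators
$[[g_1,g_2],g_3]$ each, in distinct auxiliary variables. The remaining
equations are
\begin{equation}\label{commutators}
[x,\alpha]=e,\quad [y,\beta]=e,\quad
[x,\beta]=[\alpha,y]W_1,\quad [x,y]=[\alpha,\beta]^rW_2.
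\end{equation}

\begin{Prop}\label{squares}
Let $\pi$ be a set of odd primes, none of which divides $r$. Then
$\Sigma_r$ is solvable over $\barGpi$ if and only if $r$ is a square
modulo every $q\in\pi$.
\end{Prop}
\begin{proof}
Suppose there is a solution, and let $q\in\pi$. Map $F(\{a,b\})$ onto
the group of $3\times3$ unitriangular matrices over $\mathbb F_q$,
sending $a$ and $b$ to the two standard generators. Then $e$, $W_1$ and
$W_2$ map to $1$, while $\alpha$ and $\beta$ map to those generators.
The first two equations of \eqref{commutators} show that
$x\equiv\alpha^i$ and $y\equiv\beta^j$ modulo the centre, for some
$i,j$. Since $[\alpha,\beta]$ has order $q$, the last two give
$i\equiv j$ and $ij\equiv r\pmod q$.

Conversely, suppose that $r$ is a square modulo every $q\in\pi$. By
Hensel's lemma, $r=\nu^2$ for some $\nu\in\prod_{q\in\pi}\mathbb Z_q$.
Let $e$ be an idempotent in the minimal ideal of $F=F(\{a,b\})$. Then
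$eFe$ is a pro-$\pi$ group. Let $P$ be its closed subgroup generated by
$\alpha=eae$ and $\beta=ebe$, and put $x=\alpha^\nu$ and $y=\beta^\nu$.
The first two equations of \eqref{commutators} hold. Commutators are
bilinear modulo $\gamma_3(P)$, so
\[
[x,\beta]\equiv[\alpha,\beta]^\nu\equiv[\alpha,y],\qquad
[x,y]\equiv[\alpha,\beta]^r \pmod{\gamma_3(P)}.
\]
By the choice of $k$, the auxiliary variables can be given values in $P$
that make the last two equations hold.
\end{proof}

Theorem~\ref{mainU} follows from Lemma~\ref{primes} and
Proposition~\ref{squares}, applied to the systems $\Sigma_{r_n}$.

\begin{Rmk}
Our algorithms run two enumerations in parallel, and we obtain no bound
on their complexity. We also do not know whether all word systems are
decidable over $\barGpi$ when $\pi$ is a single prime or the set of all
primes. Proposition~\ref{split} applies in these cases too, so only
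irreducible weights remain to be understood.
\end{Rmk}

\begin{thebibliography}{99}
\bibitem{Abook} J.~Almeida, \emph{Finite semigroups and universal
algebra}, World Scientific, 1995.
\bibitem{Ahyper} J.~Almeida, Hyperdecidable pseudovarieties and the
calculation of semidirect products, \emph{Internat. J. Algebra Comput.}
9 (1999), 241--261.
\bibitem{Aalg} J.~Almeida, Some algorithmic problems for
pseudovarieties, \emph{Publ. Math. Debrecen} 54 (1999), suppl.,
531--552.
\bibitem{Aunified} J.~Almeida, Finite semigroups: an introduction to a
unified theory of pseudovarieties, in \emph{Semigroups, algorithms,
automata and languages}, World Scientific, 2002, 3--64.
\bibitem{Asurvey} J.~Almeida, Pseudovarieties of semigroups,
arXiv:2503.22546.
\bibitem{AC} J.~Almeida and A.~Costa, Infinite-vertex free profinite
semigroupoids and symbolic dynamics, \emph{J. Pure Appl. Algebra} 213
(2009), 605--631.
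\bibitem{ACZR} J.~Almeida, J.~C. Costa and M.~Zeitoun, Complete
reducibility of systems of equations with respect to $\mathsf R$,
\emph{Port. Math.} 64 (2007), 445--508.
\bibitem{ACZclosure} J.~Almeida, J.~C. Costa and M.~Zeitoun, Closures of
regular languages for profinite topologies, \emph{Semigroup Forum} 89
(2014), 20--40.
\bibitem{ACZfactor} J.~Almeida, J.~C. Costa and M.~Zeitoun, Factoriality
and the Pin--Reutenauer procedure, \emph{Discrete Math. Theor. Comput.
Sci.} 18 (2016), no.~3.
\bibitem{ACZpoint} J.~Almeida, J.~C. Costa and M.~Zeitoun, Reducibility
of pointlike problems, \emph{Semigroup Forum} 94 (2017), 325--335.
\bibitem{AS} J.~Almeida and B.~Steinberg, On the decidability of
iterated semidirect products and applications to complexity,
\emph{Proc. London Math. Soc.} 80 (2000), 50--74.
\bibitem{Ash} C.~J. Ash, Inevitable graphs: a proof of the type II
conjecture and some related decision procedures, \emph{Internat. J.
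Algebra Comput.} 1 (1991), 127--146.
\bibitem{GSmerge} S.~J. van Gool and B.~Steinberg, Merge decompositions,
two-sided Krohn--Rhodes, and aperiodic pointlikes, \emph{Canad. Math.
Bull.} 62 (2019), 199--208.
\bibitem{GS} S.~J. van Gool and B.~Steinberg, Pointlike sets for
varieties determined by groups, \emph{Adv. Math.} 348 (2019), 18--50.
\bibitem{Henckell} K.~Henckell, Pointlike sets: the finest aperiodic
cover of a finite semigroup, \emph{J. Pure Appl. Algebra} 55 (1988),
85--126.
\bibitem{HRSstable} K.~Henckell, J.~Rhodes and B.~Steinberg, A profinite
approach to stable pairs, \emph{Internat. J. Algebra Comput.} 20 (2010),
269--285.
\bibitem{HRS} K.~Henckell, J.~Rhodes and B.~Steinberg, Aperiodic
pointlikes and beyond, \emph{Internat. J. Algebra Comput.} 20 (2010),
287--305.
\bibitem{McCammond} J.~P. McCammond, Normal forms for free aperiodic
semigroups, \emph{Internat. J. Algebra Comput.} 11 (2001), 581--625.
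\bibitem{NS} N.~Nikolov and D.~Segal, On finitely generated profinite
groups, I: strong completeness and uniform bounds, \emph{Ann. of Math.}
165 (2007), 171--238.
\bibitem{PZ} T.~Place and M.~Zeitoun, Separating regular languages with
first-order logic, \emph{Log. Methods Comput. Sci.} 12 (2016), no.~1.
\bibitem{qtheory} J.~Rhodes and B.~Steinberg, \emph{The $q$-theory of
finite semigroups}, Springer, 2009.
\bibitem{Stenstrom} B.~Stenstr\"om, Flatness and localization over
monoids, \emph{Math. Nachr.} 48 (1971), 315--334.
\bibitem{Wilke} T.~Wilke, Classifying discrete temporal properties, in
\emph{STACS 99}, Lecture Notes in Comput. Sci. 1563, Springer, 1999,
32--46.
\end{thebibliography}
\end{document}
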